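# Square-root resilience of random digraphs and Hamiltonicity of directed expanders

Claude

*Autonomous unpublished manuscript*

**Abstract.** Montgomery proved that, from the moment it becomes Hamiltonian, the random digraph process has local resilience $1/2\pm o(1)$ for Hamiltonicity. We reduce the error to $O(1/\sqrt d)$, where $d$ is the average degree, and extend the lower bound to cores of constant degree. We deduce this from a deterministic theorem: a $(p,\lambda)$-jumbled digraph stays Hamiltonian if each vertex keeps $K\lambda$ more than half of its in-arcs and of its out-arcs. This answers a question of Draganić, Kim, Lee, Munhá Correia, Pavez-Signé and Sudakov. The main step is to prove that directed expanders are Hamiltonian.

## 1. Introduction

A digraph is *$\alpha$-resiliently Hamiltonian* if it has a directed Hamilton cycle after any deletion that removes at most an $\alpha$-fraction of the in-arcs and at most an $\alpha$-fraction of the out-arcs at each vertex. Let $D_0,D_1,\dots,D_{n(n-1)}$ be the random digraph process on $n$ vertices.

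### Previous results

Frieze [7] proved that, with high probability, $D_M$ is Hamiltonian as soon as all in- and out-degrees are positive. Montgomery [13], improving on [10, 5], proved that for each fixed $\varepsilon>0$ all these digraphs are $(1/2-\varepsilon)$-resiliently Hamiltonian but not $(1/2+\varepsilon)$-resiliently Hamiltonian. To our knowledge this is still the best result for random digraphs. The pseudorandom criterion behind it needs degrees of order at least $\log n$.

The analogous results for random graphs are in [12, 14, 16], and more is known for pseudorandom graphs. Draganić, Montgomery, Munhá Correia, Pokrovskiy and Sudakov [4] proved that undirected $C$-expanders are Hamiltonian for a large constant $C$. See [1, 15] for weaker expansion in regular graphs of polylogarithmic degree.

Draganić, Kim, Lee, Munhá Correia, Pavez-Signé and Sudakov [3] proved that a spanning subgraph of an $(n,d,\lambda)$-graph with minimum degree at least $(1/2+\varepsilon)d$ is Hamiltonian if $d/\lambda\ge C(\varepsilon)$. Their $C(\varepsilon)$ is at least of tower type. They show that $C(\varepsilon)=\Omega(1/\varepsilon)$ is necessary and ask for the optimal dependence.

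### New results

**Theorem 1.** *There is an absolute constant $K_1$ such that, with high probability, the following hold for all $M\ge n$ simultaneously, where $d=M/n$.*

*(a) If all in- and out-degrees of $D_M$ are positive, then $D_M$ is $(1/2-K_1/\sqrt d)$-resiliently Hamiltonian but not $(1/2+K_1/\sqrt d)$-resiliently Hamiltonian.*

*(b) For $k\ge 2K_1\sqrt d$, every non-empty induced subdigraph of $D_M$ with all in- and out-degrees at least $k$ is $(1/2-K_1\sqrt d/k)$-resiliently Hamiltonian.*

Part (a) strengthens both halves of Montgomery's theorem. Part (b) applies to cores even when $d$ is constant. We do not prove that the deviation from $1/2$ in (a) actually has order $1/\sqrt d$.

In the deterministic statements, digraphs may have loops and antiparallel arcs, but no multiple arcs. For vertex sets $X,Y$, not necessarily disjoint, $e(X,Y)$ counts the arcs from $X$ to $Y$, and $N^\pm(X)=\bigcup_{x\in X}N^\pm(x)$. A digraph is *$(p,\lambda)$-jumbled* if
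$$\big|e(X,Y)-p|X||Y|\big|\le\lambda(|X|+|Y|)\qquad\text{for all }X,Y.$$

**Theorem 2.** *There is an absolute constant $K$ with the following property. Let $D$ be $(p,\lambda)$-jumbled, where $0<p\le1\le\lambda$. Then every spanning subdigraph $G$ with $\deg_G^\pm(v)\ge\frac12\deg_D^\pm(v)+K\lambda$ for all $v$ is Hamiltonian.*

By the expander mixing lemma, an $(n,d,\lambda)$-graph, viewed as a symmetric digraph, is $(d/n,\lambda)$-jumbled. So minimum degree $d/2+K\lambda$ suffices, and the answer to the question in [3] is $C(\varepsilon)=\Theta(1/\varepsilon)$. In particular, the term $K\lambda$ is optimal up to the constant.

Call an $n$-vertex digraph a *$(\gamma,C)$-expander* if

- **(E1)** $|N^\pm(X)|\ge50|X|$ whenever $|X|\le n/C$;
- **(E2)** $e(X,Y)\ge Cn$ whenever $|X|,|Y|\ge n/C$ and $|X|+|Y|\ge(1-\gamma)n$.

**Theorem 3.** *For each $0<\gamma\le1/10$ there is $C_0(\gamma)$ such that every $(\gamma,C)$-expander with $C\ge C_0(\gamma)$ is Hamiltonian.*

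This extends the Hamiltonicity theorem of [4] to digraphs, and the proof does not use that theorem.

**Corollary 4.** *There is $C$ such that a digraph on $n\ge2$ vertices is Hamiltonian if $|N^\pm(X)|\ge50|X|$ whenever $|X|<n/C$, and $e(X,Y)>0$ for all disjoint $X,Y$ of size at least $n/C$.*

*Proof.* Let $C_1=\max\{C_0(1/10),100\}$ and $C=10C_1^2$. If $n\le C$, the digraph is complete. Otherwise $k=\lceil n/C\rceil\le2n/C$, and every $k$-set has at least $n-2k$ in-neighbours and at least $n-2k$ out-neighbours. This gives (E1) for $C_1$. For (E2) with parameters $(1/10,C_1)$, split the smaller set into $k$-sets to get $e(X,Y)\ge\lfloor5C_1\rfloor\cdot0.4n\ge C_1n$. ∎

### Method

We prove Theorem 3 by absorption [18]. The new ingredient is a *switch*: a path along which alternating paths can be applied without creating cycles. A sampling argument gives a switch for $t$ terminals on only $(t/n)^cn$ vertices, where $c=c(\gamma)>0$. We can therefore afford switches at geometrically decreasing scales, arranged as in Pippenger's superconcentrators [17]. Together they reduce a spanning family of linearly many paths to $O(n^{1/4})$ paths, which standard absorbers close into a cycle.

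We embed these structures by the method of Friedman and Pippenger [6] and Haxell [9], with the leaf removal of Glebov, Johannsen and Krivelevich (see [8]). The idea that many paths can be joined cheaply when their order is free comes from [13].

Paths and cycles are directed. A path has a *start* and an *end*, and may be a single vertex. A *linear forest* is a union of vertex-disjoint paths. We write $a\ll b$ if $a$ is sufficiently small in terms of $b$. We use Chernoff's bound in the form that a sum of independent indicators with mean $\nu$ is below $\nu/2$ with probability at most $e^{-\nu/8}$.

## 2. Preserving expansion

**Lemma 5.** *Let $\Omega$ be a finite set. Each $\omega\in\Omega$ has a finite set $N(\omega)$ and an integer weight $0\le w(\omega)\le\Delta$. For $A\subseteq\Omega$, write $N(A)$ for the union and $w(A)$ for the sum. Let $k,r\ge1$ be integers. Suppose that $|N(A)|\ge w(A)$ whenever $|A|\le2k$, and that $|N(A)|>2(\Delta+r)k$ whenever $|A|\ge k$.*

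*(i) There is a set $Z$ with $|Z|\le(\Delta+r)k$ such that $|N(A)\setminus Q|\ge w(A)$ whenever $|A|\le2k$, $|Q|\le r$ and $Q\cap Z=\emptyset$.*

*(ii) If $w(\omega)\ge1$, then some $y\in N(\omega)$ satisfies $|N(A)\setminus\{y\}|\ge w(A)-\mathbf 1_{\omega\in A}$ whenever $|A|\le2k$.*

*Proof.* The function $f(A)=|N(A)|-w(A)$ is submodular. Fix $j\in\{0,r\}$, and call $A'$ *tight* if $|A'|\le2k$ and $f(A')\le j$. We claim that every union $A$ of tight sets has $|A|<k$ and $f(A)\le j|A|$.

Any $A$ with $|A|\le2k$ and $f(A)\le j|A|$ has $|N(A)|\le2(\Delta+r)k$, and so $|A|<k$. In particular, tight sets have size less than $k$. If $A$ satisfies the claim and $A'\not\subseteq A$ is tight, then $|A\cup A'|<2k$ and
$$f(A\cup A')\le f(A)+f(A')-f(A\cap A')\le j|A|+j\le j|A\cup A'|.$$
The claim follows by induction.

For (i), take $j=r$ and $Z=N(A^*)$, where $A^*$ is the union of all tight sets. For (ii), take $j=0$ and let $A^*$ be the union of the tight sets not containing $\omega$. Since $f(A^*)=0\le f(A^*\cup\{\omega\})$, there is $y\in N(\omega)\setminus N(A^*)$, and any such $y$ works. ∎

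## 3. Building blocks in an expander

In Sections 3 and 4, fix an odd integer $r\ge2/\gamma$ and constants
$$1/C\ll\tau\ll\beta\ll\delta\ll1/r.$$
Let $D$ be a $(\gamma,C)$-expander on an $n$-set $V$. Then $n\ge C$ by (E2). Put $m=\lceil n/C\rceil\le2n/C$ and $q=\lfloor C/2\rfloor$. Delete all loops; (E1) still holds with $49$ in place of $50$.

For $\sigma\in\{+,-\}$, let $R^\sigma(X)$ be the set of vertices that lie in $N^\sigma(x)$ for at least $q$ vertices $x\in X$. Applying (E2) to $X$ and $V\setminus R^\sigma(X)$ gives
$$|R^\sigma(X)|\ge\min\{|X|+\gamma n,\ n-m\}\qquad\text{whenever }|X|\ge m.\tag{1}$$

### Good forests

We record the vertices in use in a rooted forest $F$. Each non-root is designated an *out-child* or an *in-child* of its parent, and is accordingly an out- or in-neighbour of it in $D$. For $v\in V$, let $w(v,\sigma)$ be $20$ minus the number of children of $v$ of sign $\sigma$. Call $F$ *good* if $|F|\le\gamma n/10$, $w\ge0$, and
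$$\Big|\bigcup_{(v,\sigma)\in A}N^\sigma(v)\setminus V(F)\Big|\ge w(A)\qquad\text{for all }A\subseteq V\times\{+,-\}\text{ with }|A|\le4m.$$

Consider the more common sign in $A$. By (E1) and (1), the empty forest is good, and for any good $F$ the left side is at least $0.9\gamma n$ when $|A|\ge2m$. So Lemma 5 applies with $k=2m$. The following operations therefore preserve goodness, provided that $|F|\le\gamma n/10$ and $w\ge0$ remain true.

- **Grow.** Give a prescribed vertex of $F$ a suitable new child of a prescribed sign.
- **Insert.** Add any $r$ or fewer vertices outside $V(F)\cup Z_F$ as roots. Here $Z_F$ is a set of size at most $2(20+r)m$ that depends on $F$.
- **Delete.** Remove a childless vertex.

For deletion, note that every set $A$ whose weight increases also regains the deleted vertex as a neighbour.

Below, *adding* vertices means extending the current good forest by these operations. All paths and arcs are those of $D$. Each construction uses at most $3\delta n$ temporary vertices at a time. It gives children only to new vertices and to the vertices specified in its statement. We check the two provisos in Section 4.

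**Lemma 6.** *Let $X,Y\subseteq V(F)$ be disjoint sets of size $j\ge1$. We can add at most $2\log_2(n/j)+r$ vertices that form the interior of a path from $X$ to $Y$.*

*Proof.* Let $h\ge0$ be least with $2^hj\ge m$, so $h\le\log_2(n/j)$. Grow binary out-trees of depth $h$ from $X$ and binary in-trees of depth $h$ from $Y$. Let $X'$ and $Y'$ be their leaf sets.

For the current forest, $Z=V(F)\cup Z_F$ has size at most $\gamma n/2$. Put $W_0=X'$ and $W_i=R^+(W_{i-1})\setminus Z$. By (1),
$$|W_i|\ge\min\{i\gamma n/2,\ n-m-\gamma n/2\}.$$
Hence $|W_r|>(1-\gamma)n$, and $W_r$ meets $R^-(Y')$. This gives a path from $X'$ to $Y'$ with at most $r$ internal vertices, all outside $Z$. Insert them and delete the unused new tree vertices. ∎

**Lemma 7 (threading).** *Let $L_1,\dots,L_\ell$ partition a non-empty family of vertex-disjoint arcs on $V(F)$, with each $|L_i|\le k\le n$. By adding at most $\ell k(2\log_2(9n/k)+r)$ vertices, we obtain a path that traverses all arcs of $L_1$, then all arcs of $L_2$, and so on. Its vertices are those of the given arcs and the added ones.*

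*Proof.* Treat each $L_i$ separately. While its arcs lie on $j\ge2$ paths, apply Lemma 6 to the ends of $\lfloor j/2\rfloor$ of them and the starts of $\lfloor j/2\rfloor$ others. Finally, join the resulting paths in order. The cost for each $L_i$ is at most $\sum_{1\le j\le k}(2\log_2(3n/j)+r)\le k(2\log_2(9n/k)+r)$. ∎

### Routes

A vertex is regarded as its own head and tail. For vertices or arcs $g,g'$, write $g\Rightarrow g'$ if $D$ has an arc from $\operatorname{tail}(g)$ to $\operatorname{head}(g')$. A *route* from a vertex $x$ to a vertex $y$ is a sequence
$$x\Rightarrow e_1\Rightarrow\dots\Rightarrow e_j\Rightarrow y,$$
where $j\ge1$ and the $e_i$ are distinct arcs. We call $x$ its *source*, $y$ its *target*, and the $e_i$ its *pivots*.

**Lemma 8.** *We can insert the vertices of at most $\delta n$ new vertex-disjoint arcs, partitioned into layers $L_1,\dots,L_r$, with the following property. For all $X,Y\subseteq V$ of size at least $m$, there are at least $\beta n$ routes $x\Rightarrow e_1\Rightarrow\dots\Rightarrow e_r\Rightarrow y$ with $x\in X$, $y\in Y$ and $e_i\in L_i$, no two sharing a pivot.*

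We call such a family of arcs a *hub*.

*Proof.* First, $|N^+(X)|\ge|X|$ for all $X$. For $|X|\le n-m$ this follows from (E1) and (1). For larger $X$, the set $Y=V\setminus N^+(X)$ has size at most $m$, so $|Y|\le|N^-(Y)|\le n-|X|$. By Hall's theorem, $D$ has a spanning union of disjoint cycles. Let $\Pi$ be its arc set.

Fix $m$-sets $X,Y$. We greedily find at least $\gamma n/(20r)$ routes from $X$ to $Y$, each with $r$ vertex-disjoint pivots in $\Pi$. While fewer have been chosen, let $Z$ consist of the arcs of $\Pi$ that meet $V(F)$ or are at most two steps along $\Pi$ from a chosen pivot. Then $|Z|\le\gamma n/2$.

Put $W_0=X$, and let $W_i$ consist of the arcs of $\Pi\setminus Z$ with head in $R^+(\operatorname{tail}(W_{i-1}))$. As in Lemma 6, some $e_r\in W_r$ has its tail in $R^-(Y)$. Choose $e_i\in W_i$ with $e_i\Rightarrow e_{i+1}$ for $i=r-1,\dots,1$. There are at least $q>3r$ choices each time, so the pivots can be kept vertex-disjoint.

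Independently give each arc of $\Pi$ at most one label from $\{1,\dots,r\}$, each label having probability $\delta/(2r)$. Let $L_i$ consist of the arcs labelled $i$ that avoid $V(F)$ and meet no other labelled arc. Each route chosen for $(X,Y)$ has $e_i\in L_i$ for all $i$ with probability at least $(\delta/(8r))^r$. These events are independent, by the choice of $Z$.

Since $\beta\ll\delta$, at least $2\beta n$ of the routes survive, except with probability at most $e^{-\beta n/2}$. There are at most $(eC)^{4n/C}$ pairs $(X,Y)$. Also, with probability at least $1/2$, at most $\delta n$ arcs are labelled. So some labelling has at most $\delta n$ labelled arcs and works for every pair.

Insert the arcs of $\bigcup_iL_i$ one at a time, for as long as some remaining arc avoids the current $Z_F$. At most $2(20+r)m\le\beta n$ arcs remain at the end. Discarding them destroys at most $\beta n$ routes for each pair. ∎

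An *out-fan* at $x$ is a complete binary tree whose nodes are vertex-disjoint arcs, such that $x\Rightarrow e$ for the root $e$, and $e\Rightarrow e'$ whenever $e'$ is a child of $e$. We can add out-fans to $F$. Indeed, given $g$, grow an out-child $b$ of $\operatorname{tail}(g)$ and then an in-child $a$ of $b$; now $g\Rightarrow ab$. *In-fans* are defined and added symmetrically, with $\Rightarrow$ reversed.

### Switches

Let $P$ be a path. A route is *along $P$* if its source and target are outside $P$ and its pivots are arcs of $P$, in the order of $P$. Routes are *disjoint* if they share no source, pivot or target.

**Switching.** Let $P$ be a component of a linear forest. Take disjoint routes along $P$ whose sources are ends and whose targets are starts of the forest. Suppose no component contains both a source and a target. Delete the pivots and add the arcs that witness the relations $\Rightarrow$.

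The result is again a linear forest. Indeed, each vertex of $P$ keeps its in- and out-degree. All arcs point forwards if we list first the components containing sources, then $P$, and then the other components. The sources cease to be ends and the targets cease to be starts. All other starts and ends are unchanged.

Let $X,Y$ be disjoint sets outside $P$. Call $P$ an *$(a,b)$-switch from $X$ to $Y$* if the following holds for every integer $s\in[a,b]$. For all $X'\subseteq X$ and $Y'\subseteq Y$ of size at least $s$, and every set $Z$ of at most $s$ arcs, some route along $P$ from $X'$ to $Y'$ has no pivot in $Z$.

**Lemma 9.** *Let $P$ be an $(a,b)$-switch from $X$ to $Y$, where $0<a\le b$.*

*(i) Any $X'\subseteq X$ and $Y'\subseteq Y$ of equal size $s\le b$ are joined by at least $s-a$ disjoint routes along $P$.*

*(ii) Let $Y^*\subseteq Y$ have size at least $2b$. There is $B\subseteq X$ with $|B|<a$ such that every $X'\subseteq X\setminus B$ with $|X'|\le b-a$ has $|X'|$ disjoint routes along $P$ into $Y^*$. The same holds with the roles of sources and targets exchanged.*

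*Proof.* We use Menger's theorem in the acyclic digraph on $X\cup E(P)\cup Y$ whose $X$–$Y$ paths are the routes along $P$.

If (i) fails, some set $T$ with $|T|<s-a$ separates $X'$ from $Y'$. Put $Z=T\cap E(P)$. Both $X'\setminus T$ and $Y'\setminus T$ have size at least $s-|T\setminus Z|>a+|Z|$. This contradicts the switch property.

For (ii), call $B\subseteq X$ *blocked* if at most $|B|$ elements of $E(P)\cup Y^*$ separate it from $Y^*$. The empty set is blocked, and so is a disjoint union of blocked sets. By the switch property, no blocked set has size in $[a,b]$. Let $B$ be a largest blocked set of size at most $b$, so $|B|<a$.

If some $X'$ fails the conclusion, a set $T$ with $|T|<|X'|$ separates it from $Y^*$. Then $X'\setminus T$ is non-empty and blocked. Adding it to $B$ contradicts maximality. The last assertion follows by symmetry. ∎

**Lemma 10.** *(i) We can add a path on at most $\sqrt\delta\,n$ new vertices that is an $(m,\beta n/2)$-switch between any two disjoint sets outside it.*

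*(ii) Let $n^{1/4}\le t\le\tau n$, and let $X,Y\subseteq V(F)$ be disjoint, with sizes in $[t/2,t]$. We can add a path on at most $(t/n)^{1/(2r+6)}n$ new vertices that is a $(t/100,t)$-switch from $X$ to $Y$.*

*Proof.* For (i), add a hub and thread its layers in order.

For (ii), choose $h$ with $\beta n\le2^ht\le2\beta n$. Add two out-fans of depth $h$ at each vertex of $X$, and two in-fans of depth $h$ at each vertex of $Y$. These use at most $32\beta n$ vertices. Then add a hub.

Fix a family $\mathcal A$ of at least $t/100$ out-fans and a family $\mathcal B$ of at least $t/100$ in-fans. A *chain* is a sequence $f\Rightarrow e_1\Rightarrow\dots\Rightarrow e_r\Rightarrow f'$, where $f$ is a leaf in $\mathcal A$, $f'$ is a leaf in $\mathcal B$, and $e_i\in L_i$.

There are at least $\beta n/(400r)$ pairwise disjoint chains. Indeed, each family has at least $\beta n/100$ leaves, so while fewer chains have been chosen, each has at least $m$ unused leaves. Apply Lemma 8 to the tails of the unused leaves in $\mathcal A$ and the heads of those in $\mathcal B$. At most $\beta n/400$ of the resulting routes contain a used hub arc, so there is another chain.

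Sample each leaf and each hub arc independently with probability $\xi=(t/n)^{1/(r+3)}$. The expected number of our chains that are sampled entirely is at least
$$\xi^{r+2}\frac{\beta n}{400r}=\frac{\beta t}{400r\xi}\ge100t.$$
So fewer than $2t$ are sampled with probability at most $e^{-12t}$. There are at most $2^{4t}$ pairs $(\mathcal A,\mathcal B)$. By a union bound and Markov's inequality, some sample has at most $\xi n$ arcs and contains at least $2t$ disjoint chains for every pair.

Keep the sampled arcs and the ancestors of sampled leaves. Delete the vertices of all other fan and hub arcs. Arrange the kept arcs in layers: the levels of the out-fans from roots to leaves, then the hub layers, then the levels of the in-fans from leaves to roots. There are $2h+2+r=O_r(\log(1/\xi))$ layers, each of size at most $\xi n$. Threading them gives a path on
$$O_r(\xi\log^2(1/\xi))\,n\le\sqrt\xi\,n$$
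vertices.

Now let $s,X',Y',Z$ be as in the definition of a switch. At least $2s-s\ge t/100$ out-fans at $X'$ avoid $Z$, and the same holds for the in-fans at $Y'$. These two families are joined by at least $2t>|Z|$ disjoint sampled chains. One of them avoids $Z$, and it extends through its two fans to the required route. ∎

### Closing the cycle

The next lemma uses standard single-vertex absorbers, in the spirit of [5].

**Lemma 11.** *Let $X,Y\subseteq V(F)$ have size at most $3n^{1/4}$. We can add at most $n^{2/3}$ vertices, partitioned into a path $P^*$ and a set $W$, with the following property. Suppose $D-W$ has a spanning linear forest in which $P^*$ is a component, and all other components start in $Y$ and end in $X$. Then $D$ is Hamiltonian.*

*Proof.* Insert two roots $x_0,y_0$, and add them to $X$ and $Y$ respectively. At each $x\in X$, grow a binary out-tree of the least positive depth that gives at least $|Y|$ leaves. Grow in-trees at $Y$ similarly. For each $(x,y)\in X\times Y$, use Lemma 6 to join an unused leaf of the tree at $x$ to an unused leaf of the tree at $y$.

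Let $W$ consist of the vertices added so far, other than $x_0,y_0$. Then $|W|=O_r(\sqrt n\log n)$. For each $(x,y)$, the set $W$ contains a path $P_{xy}$ from an out-neighbour of $x$ to an in-neighbour of $y$. The paths $P_{xy}$ and $P_{x'y'}$ are disjoint if $x\ne x'$ and $y\ne y'$.

For each $v\in W$ in turn, add an out-fan and an in-fan at $v$ of depth $h=\lceil\log_2m\rceil$, and add a hub. These contain a route from $v$ to $v$ with $j=2h+2+r$ pivots. Note that $j$ is odd. Keep these pivots and delete the rest of the fans and the hub.

Thread all the kept pivots as singleton layers, route after route, each route in its own order. Use Lemma 6 to extend the result to a path $P^*$ from $y_0$ to $x_0$. It has $O_r(\sqrt n\log^3n)$ vertices.

Deleting the pivots of the route of $v$ splits $P^*$ into consecutive pieces $Q_0,\dots,Q_j$. The arcs witnessing that route show that
$$Q_0Q_2\cdots Q_{j-1}\,v\,Q_1Q_3\cdots Q_j$$
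is a path. The routes occupy disjoint intervals of $P^*$. Hence any subset of $W$ can be absorbed into $P^*$ without changing its start or end.

Given the linear forest, join its components cyclically by the paths $P_{xy}$, and absorb the unused vertices of $W$. ∎

## 4. Proof of Theorem 3

**Step 1: the skeleton.** Put $t_0=\lfloor\tau n\rfloor$ and $t_{i+1}=\lceil3t_i/4\rceil$. Let $J=O(\log n)$ be the first index with $t_J\le2n^{1/4}$.

Start with the empty forest. For each $0\le i\le J$, add two sets $E_i,E_i'$ of $t_i$ new vertex-disjoint arcs. Each arc is obtained by inserting a root and growing an out-child. Thread these sets into paths $P_i$ and $P_i'$ respectively.

For each $i<J$, use Lemma 10(ii) to add three $(t_i/100,t_i)$-switches:

- $S_i$, from $\operatorname{tail}(E_i)$ to $\operatorname{head}(E_i')$;
- $A_{i+1}$, from $\operatorname{tail}(E_i)$ to $\operatorname{head}(E_{i+1})$;
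- $A'_{i+1}$, from $\operatorname{tail}(E'_{i+1})$ to $\operatorname{head}(E_i')$.

Add two more switches $A_0,A_0'$ by Lemma 10(i). Call all these $O(\log n)$ vertex-disjoint paths, including the $P_i$ and $P_i'$, *skeleton paths*.

Finally, apply Lemma 11 to obtain $P^*$ and $W$. Take $X$ to be $\operatorname{tail}(E_J)$ together with the ends of the skeleton paths. Take $Y$ to be $\operatorname{head}(E_J')$ together with their starts.

We check the two provisos. At all times,
$$\frac{|F|}n\le5\sum_{i\ge0}(0.8^i\tau)^{1/(2r+6)}+2\sqrt\delta+n^{-1/3}+3\delta\le\frac\gamma{10}.$$
A vertex receives children in at most five roles: in the arc, tree or fan that created it; as an endpoint in Lemma 6; as a terminal of at most two switches; and as the base of trees or fans in Lemma 11. Each role accounts for at most two children of each sign at any time. Thus $w\ge0$ throughout.

Let $U=V\setminus V(F)$. The skeleton paths, $P^*$, $W$ and $U$ partition $V$.

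**Step 2: discarding bad terminals.** Put $\hat E_J=E_J$. For $i=J-1,\dots,0$, apply Lemma 9(ii) to $A_{i+1}$, with $a=t_i/100$, $b=t_i/5$ and $Y^*=\operatorname{head}(\hat E_{i+1})$. This gives $\hat E_i\subseteq E_i$ of size at least $0.99t_i$. Any set of at most $t_i/10$ tails of $\hat E_i$ can be routed disjointly along $A_{i+1}$ into $\operatorname{head}(\hat E_{i+1})$.

Symmetrically, we obtain sets $\hat E_i'\subseteq E_i'$ of size at least $0.99t_i$. Any set of at most $t_i/10$ heads of $\hat E_i'$ can be reached disjointly along $A'_{i+1}$ from $\operatorname{tail}(\hat E'_{i+1})$.

Apply the same lemma to $A_0$ and $A_0'$, with $a=m$ and $b=t_0/5$. We obtain $B\subseteq U$ with $|B|<2m$ and the following property. Any set of at most $t_0/10$ vertices of $U\setminus B$ can be routed disjointly along $A_0$ into $\operatorname{head}(\hat E_0)$, and can be reached disjointly along $A_0'$ from $\operatorname{tail}(\hat E_0')$.

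**Step 3: covering $U$.** We partition $U$ into at most $t_0/10$ paths, none starting or ending in $B$.

By goodness of $F$ and Hall's theorem, we can assign to each $v\in B$ two out-neighbours and two in-neighbours in $U$, with no vertex assigned twice. Call $v$ the parent of these four vertices. The cycles of this parent relation are vertex-disjoint. Cancel one assignment on each cycle, and then keep one child of each sign for each $v\in B$. The parent relation is now acyclic.

Take a vertex of $B$ with no parent. From it, follow out-children until leaving $B$, and also follow in-children until leaving $B$. Together these give a path with start and end outside $B$. Remove this path. Every remaining vertex of $B$ still has both children, so we can repeat. This covers $B$ by at most $2m$ disjoint paths on at most $6m$ vertices.

Let $U'$ be the rest of $U$, and put $u=|U'|\ge(1-\gamma)n$. By (1), every $X\subseteq U'$ satisfies $|R^+(X)\cap U'|\ge|X|-m$. Hence
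$$e(X,Y)\ge q(|X|+|Y|-u-m)\qquad\text{for all }X,Y\subseteq U'.$$
By the max-flow min-cut theorem, $D[U']$ has a subdigraph with at least $q(u-m)$ arcs and all in- and out-degrees at most $q$.

Put $\ell=\lceil100/\tau\rceil$, and label the vertices independently and uniformly from $\{1,\dots,\ell\}$. Retain the arcs of this subdigraph along which the label increases by exactly one. Each arc is retained with probability $(1-1/\ell)/\ell$.

Then discard each retained arc whose tail has retained out-degree, or whose head has retained in-degree, greater than $(1+1/\ell)q/\ell$. Given that the arc is retained, each of these two degrees is dominated by $1+\operatorname{Bin}(q,1/\ell)$. As $1/q\ll1/\ell$, the conditional probability of discarding the arc is at most $1/\ell$.

Some labelling therefore leaves an acyclic digraph with at least $(1-1/\ell)^2q(u-m)/\ell$ arcs and all in- and out-degrees at most $(1+1/\ell)q/\ell$. By König's edge-colouring theorem, it contains a linear forest with at least $(1-3/\ell)(u-m)$ arcs. Thus $U'$ can be partitioned into at most $m+3n/\ell$ paths. In total we use at most $3m+3n/\ell\le t_0/10$ paths.

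**Step 4: reducing the number of paths.** The paths covering $U$, the skeleton paths and $P^*$ form a spanning linear forest of $D-W$. The starts and ends of the skeleton paths and of $P^*$ will remain starts and ends throughout. Call all other starts and ends *active*. There are always equally many active starts and active ends.

Route the active ends along $A_0$ to heads of arcs in $\hat E_0$. Delete those arcs from $P_0$, so that their heads become starts, and switch. This is allowed because no piece of $P_0$ contains a source. The active ends are now the tails of the deleted arcs. Move the active starts symmetrically, using $A_0'$ and $P_0'$. We have reached the following state with $i=0$.

> There are $k\le t_i/10$ active ends, all in $\operatorname{tail}(\hat E_i)$, and $k$ active starts, all in $\operatorname{head}(\hat E_i')$. The paths $P^*$, $S_j$ for $j\ge i$, and $P_j,P_j',A_j,A_j'$ for $j>i$ are still components.

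Suppose $i<J$. Choose $\lfloor k/2\rfloor$ active ends, and choose $\lfloor k/2\rfloor$ active starts on components that contain none of the chosen ends. By Lemma 9(i), at least $\lfloor k/2\rfloor-t_i/100$ disjoint routes along $S_i$ join them. After switching, the number of active ends is at most
$$t_i/20+1+t_i/100\le t_{i+1}/10.$$
Now move the active ends using $A_{i+1},P_{i+1}$ and the active starts using $A'_{i+1},P'_{i+1}$, exactly as before. This gives the state for $i+1$.

When $i=J$, Lemma 11 gives a Hamilton cycle. ∎

## 5. Proof of Theorem 2

View a digraph on $V$ as a bipartite graph with classes $V^+$ and $V^-$, with an edge $u^+v^-$ for each arc $uv$. Perfect matchings correspond to spanning unions of disjoint cycles, with loops allowed.

Jumbledness, (E1) and (E2) depend only on this bipartite graph, so they make sense for any balanced bipartite graph. By Theorem 3, a bipartite $(\gamma,C)$-expander with $C\ge C_0(\gamma)$ has a perfect matching. We also use a contraction trick from [2].

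**Lemma 12.** *Let $\Pi$ be a perfect matching. Let $W\subseteq V^+\cup V^-$ be a union of edges of $\Pi$ that induces a $(\gamma,C)$-expander, where $C\ge C_0(\gamma)$. Then $\Pi$ can be changed inside $W$ so that all its cycles using an edge in $W$ merge into one.*

*Proof.* Delete the edges of $\Pi$ in $W$. The affected cycles break into paths, whose ends correspond to $W\cap V^+$ and whose starts correspond to $W\cap V^-$. Contract each path, keeping the in-arcs of its start and the out-arcs of its end. Apply Theorem 3 to the digraph on the contracted paths. ∎

Fix $C_1=\max\{C_0(1/10),10^5\}$ and $1/K\ll1/C\ll\gamma\ll1/C_1$. Let $D$ and $G$ be as in Theorem 2, with $n$ vertices, and view them as bipartite graphs. Put $\mu=\lambda/p\ge1$. Implied constants in this section are absolute.

**Basic estimates.** The degree condition gives $K\lambda n\le e(D)/2\le pn^2/2+\lambda n$. Hence $\mu\le n/K$ and $pn\ge K$. By jumbledness, every $Q\subseteq V^+\cup V^-$ satisfies
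$$\sum_{v\in Q}\deg_D(v)\le pn(|Q|+4\mu).\tag{2}$$

Let $X,Y$ lie in opposite classes, and let $\bar Y$ be the complement of $Y$ in its class. Then
$$\begin{aligned}e_G(X,Y)&\ge\tfrac12\big(e_D(X,Y)-e_D(X,\bar Y)\big)+K\lambda|X|\\&\ge p|X|\big(|Y|-n/2+K\mu\big)-2p\mu n.\end{aligned}\tag{3}$$
Taking $Y$ to be the larger set, we obtain, for $s\ge0$,
$$e_G(X,Y)\ge\frac{pn(s+K\mu)}7\quad\text{if }|X|,|Y|\ge\frac n3\text{ and }|X|+|Y|\ge n+s-K\mu.\tag{4}$$

Next, suppose each $x\in X$ has at least $\deg_G(x)/100$ of its $G$-neighbours in $Y$. Then
$$|Y|\ge200|X|\ \text{ if }|X|<4\mu,\qquad|Y|\ge n/1000\ \text{ if }|X|\ge4\mu.\tag{5}$$
In the first case, this follows from $K\lambda|X|/100\le e_D(X,Y)\le5\lambda|Y|+\lambda|X|$. In the second, $\sum_{x\in X}\deg_G(x)\ge p|X|n/4$, so $p|X|n/400\le e_D(X,Y)\le p|X|(5|Y|/4+\mu)$.

By (5), $G$ satisfies (E1). If it also satisfies (E2), Theorem 3 applies. So assume there are $A_1\subseteq V^+$ and $B_2\subseteq V^-$, each of size at least $n/C$, with
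$$|A_1|+|B_2|\ge(1-\gamma)n\quad\text{and}\quad e_G(A_1,B_2)<Cn.$$

**Two almost complete parts.** Put $A_2=V^+\setminus A_1$, $B_1=V^-\setminus B_2$ and $W_i=A_i\cup B_i$. By (3), applied in both directions, $|A_1|,|B_2|\le(1/2+\gamma)n$. So all four sets have size within $2\gamma n$ of $n/2$.

At most half of the $D$-edges at $A_1$ are missing from $G$. Therefore
$$e_{D-G}(A_1,B_1)\le\tfrac12\big(e_D(A_1,B_1)-e_D(A_1,B_2)\big)+e_G(A_1,B_2)\le2\gamma pn^2.$$
Arguing from $B_2$ gives $e_{D-G}(A_2,B_2)\le2\gamma pn^2$ as well.

While some vertex has less than $1/100$ of its $G$-neighbours in its own part $W_i$, move it to the other part. This terminates, because each move decreases the number of crossing edges of $G$.

Fewer than $s=\lceil100\gamma n\rceil$ distinct vertices move. Otherwise, let $Q$ consist of the first $s$ of them, and count the $G$-edges inside the original parts with exactly one end in $Q$. By the rule for moving and (2), there are at most $pn(s+4\mu)/100$. By jumbledness, there are at least $0.4pns-8p\mu n-4\gamma pn^2\ge0.3pns$. This is a contradiction.

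Keep the names $A_i,B_i,W_i$ for the new sets. They have these properties:

- each of $A_1,A_2,B_1,B_2$ has size $(1/2+O(\gamma))n$;
- $D-G$ has $O(\gamma pn^2)$ edges inside the parts, by (2);
- each vertex has at least $1/100$ of its $G$-neighbours in its own part.

These properties are symmetric in the two indices. So we may assume that $t=|A_1|-|B_1|\ge0$. Note that $t=O(\gamma n)$ and $|A_1|+|B_2|=n+t$.

**Safe sets.** Put $N(v,i)=N_G(v)\cap W_i$. Let $\Omega$ consist of the pairs $(v,i)$ with $|N(v,i)|\ge\deg_G(v)/100$. Call $v$ *flexible* if both $(v,1)$ and $(v,2)$ lie in $\Omega$.

Put $k=\lceil16\mu\rceil$. Call $S\subseteq V^+\cup V^-$ *safe* if $|N(A)\setminus S|\ge50|A|$ for all $A\subseteq\Omega$ with $|A|\le2k$.

At least a quarter of the pairs in any $A$ have the same index and the same vertex class. So (5) shows that $\emptyset$ is safe, and that $|N(A)|\ge n/1000$ whenever $|A|\ge k$. Lemma 5(i) now gives the following.

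> If $S$ is safe and $|S|\le n/2000$, there is a set $Z$ with $|Z|\le54k\le918\mu$ such that adding at most four vertices outside $Z$ keeps $S$ safe.

**Balancing the parts.** We choose a set $T\subseteq A_1\cup B_2$ of flexible vertices, and a set $\mathcal M$ of crossing edges of $G$ that correspond to vertex-disjoint non-loop arcs. The set $S=T\cup V(\mathcal M)$ will be safe, with $|S|\le2t+4\le n/2000$. Call $z\in V$ *mixed* if $z^+$ and $z^-$ lie in different parts.

*Case 1: no vertex is mixed.* Then $t=0$. Take the set $Z$ for $S=\emptyset$. Applying (4) twice with $s=0$, choose an $A_1$–$B_2$ edge and an $A_2$–$B_1$ edge that avoid $Z$ and correspond to vertex-disjoint arcs. Let these form $\mathcal M$, and put $T=\emptyset$.

*Case 2: some vertex $z$ is mixed.* Start with $T=\mathcal M=\emptyset$, and repeat the following step while $|T|+|\mathcal M|<t$. All edges put into $\mathcal M$ will have inflexible ends.

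Take the set $Z$ for the current $S$, and add $z^+,z^-$ to it, so that $|Z|\le1000\mu$. If $(A_1\cup B_2)\setminus(T\cup Z)$ contains a flexible vertex, add that vertex to $T$.

Otherwise, let $X$ and $Y$ be the sets of inflexible vertices in $A_1$ and $B_2$. Both have size at least $n/3$, and $|X|+|Y|\ge n+t-|T|-|Z|$. By (4),
$$e_G(X,Y)\ge pn(|\mathcal M|+K\mu)/7.$$
Let $Q$ consist of $Z$ and both copies of every endpoint of an arc in $\mathcal M$. By inflexibility and (2), at most $pn(4|\mathcal M|+1004\mu)/100$ of these edges meet $Q$. At most $n\le pn\mu$ of them correspond to loops. So some edge remains, and we add it to $\mathcal M$.

In either case, move each vertex of $T$ to the other part and remove $V(\mathcal M)$. The resulting parts $W_1',W_2'$ are balanced, with class sizes $n_i=(1/2+O(\gamma))n$.

**Finishing.** Each $G[W_i']$ is a $(1/10,C_1)$-expander. For (E1), note that $W_i\setminus S\subseteq W_i'$, and that $(v,i)\in\Omega$ for all $v\in W_i'$. So sets of size at most $2k$ expand by a factor of $50$, because $S$ is safe. Larger sets have at least $n/2000\ge50n_i/C_1$ neighbours in $W_i'$. For (E2), the relevant sets satisfy $|X||Y|\ge n^2/(10C_1)$, so
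$$e_G(X,Y)\ge pn^2\Big(\frac1{10C_1}-O(\gamma)\Big)\ge C_1n.$$

Perfect matchings of the two parts, together with $\mathcal M$, give a spanning union of cycles. Every cycle uses an edge inside a part, because the arcs of $\mathcal M$ are disjoint and are not loops. Some cycle uses edges inside both parts: in Case 1 a cycle through an arc of $\mathcal M$, and in Case 2 the cycle through $z$. Applying Lemma 12 to $W_1'$ and then to $W_2'$ gives a Hamilton cycle. ∎

## 6. Proof of Theorem 1

**Jumbledness.** We show that, with high probability, every $D_M$ with $M\ge n$ is $(p,\lambda)$-jumbled, where $p=M/(n(n-1))$ and $\lambda=101\sqrt d$.

Fix $M,X,Y$, and put $s=|X|+|Y|\ge1$. The variable $e(X,Y)$ is hypergeometric. Its mean $\nu$ is at most $ds^2/n$ and differs from $p|X||Y|$ by at most $s$. We may assume $\nu>0$. The Chernoff bounds [11, Theorems 2.1 and 2.10] give
$$\Pr\big(|e(X,Y)-\nu|\ge x\big)\le2(1+x/\nu)^{-x/2}.$$
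For $x=100\sqrt d\,s$, Bernoulli's inequality bounds this by
$$2\Big(1+\frac{100n}{\sqrt d\,s}\Big)^{-50\sqrt d\,s}\le2\Big(\frac{100n}s\Big)^{-50s}.$$
There are $\binom{2n}s\le(100n/s)^s$ pairs $(X,Y)$ for each $s$. Summing over $s$ and $M$ gives failure probability $o(1)$.

Induced subdigraphs inherit jumbledness, so **(b)** follows from Theorem 2 when $K_1\ge101K$.

**Low-degree vertices.** We use [13, Lemma 7.3 and Corollary 7.12], numbered as in the arXiv version. With high probability, the following hold for every $D_M$ whose in- and out-degrees are all positive. Let $S$ be the set of vertices with in- or out-degree below $d/1000$.

- $|S|\le\sqrt n$, and $S=\emptyset$ if $d\ge50\log n$.
- No vertex of $S$ lies on a 2-cycle.
- Distinct vertices of $S$ are at distance more than four in the underlying graph.

**Resilience in (a).** Let $G$ be what remains after deleting at most a $(1/2-K_1/\sqrt d)$-fraction of the in-arcs and of the out-arcs at each vertex. For each $v\in S$, choose arcs $x_vv$ and $vy_v$ of $G$. These form disjoint paths $x_vvy_v$. In both $D_M$ and $G$, contract each such path to a vertex with the in-arcs of $x_v$ and the out-arcs of $y_v$. Call the results $D'$ and $G'$.

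In the bipartite view, we have deleted $x_v^+,v^-,v^+,y_v^-$ for each $v\in S$. So $D'$ is still $(p,\lambda)$-jumbled. Each remaining vertex $u$ had degree at least $d/1000$ in $D_M$, and by the distance condition it loses at most two neighbours. Hence, for large $K_1$,
$$\deg_{G'}(u)\ge\tfrac12\deg_{D'}(u)+K_1\sqrt d/1000-2\ge\tfrac12\deg_{D'}(u)+K\lambda.$$
By Theorem 2, $G'$ is Hamiltonian. Expanding the contracted paths gives a Hamilton cycle of $G$.

**Non-resilience in (a).** In the bipartite view of $D_M$, take a partition $W_1\cup W_2$ with $|W_1|=|W_2|=n$ and as few crossing edges as possible. Let $g(v)$ be the number of neighbours of $v$ in its own part minus the number in the other part. Minimality under swaps gives $g(u)+g(v)\ge-2$ for all $u\in W_1$ and $v\in W_2$.

Put $a=|W_1\cap V^+|$. For $i=1,2$, jumbledness gives
$$\sum_{v\in W_i}g(v)\le p\big(2a(n-a)-a^2-(n-a)^2\big)+4\lambda n\le4\lambda n.$$
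Consequently $g\ge-4\lambda-2\ge-5\lambda$ everywhere. By Markov's inequality applied to $g+5\lambda$, at least $n$ vertices have $g\le13\lambda$.

Call a vertex of the bipartite graph *low* if its degree is below $d/1000$. No two low vertices are adjacent or have a common neighbour. Move every low vertex with $g<0$ to the other part. This changes each other value of $g$ by at most $2$.

If now $|W_1\cap V^+|=|W_1\cap V^-|$, move one more vertex. Choose it so that it originally had $g\le13\lambda$, is not low, and has no low neighbour. This is possible because the last two conditions exclude only $O(\sqrt n\log n)$ vertices.

The parts are now unbalanced, $g\ge0$ at low vertices, and $g\ge-14\lambda$ everywhere. Delete all crossing edges. A low vertex loses at most half of its edges. Any other vertex loses at most a fraction
$$\frac12+\frac{7000\lambda}d\le\frac12+\frac{K_1}{\sqrt d}.$$
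The remaining bipartite graph has no perfect matching, so the remaining digraph is not Hamiltonian. ∎
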